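\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\bl}{\bar\lambda}
\newcommand{\tu}{\tilde u}
\newcommand{\pa}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Mom}{\mathrm{Mom}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Blow up speeds for double power NLS]{Classification of blow up speeds near the ground state for a double power nonlinear Schr\"odinger equation}
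\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $H^1$ solutions of
$$i\pa_tu+\Delta u+|u|^{\frac4d}u+\epsilon|u|^{p-1}u=0,\quad \epsilon=\pm1,\quad 1<p<1+\tfrac4d,\quad d\le3,$$
whose mass is at most slightly above that of the ground state. For $\epsilon=1$, Le Coz, Martel and Rapha\"el constructed a solution blowing up with speed $(T-t)^{-4/(4+d(p-1))}$, and asked whether this regime and the log-log regime are the only ones. We prove that they are the only finite time regimes for $d=3$, without symmetry, and for even solutions when $d=1$. In the second regime we determine exactly which residual profiles occur. For $\epsilon=-1$, every solution which is unbounded in $H^1$ blows up in finite time with the log-log speed. No decay or additional regularity is assumed. We use the spectral property of Merle and Rapha\"el, whose proof is analytic for $d=1$ and numerically assisted for $d=2,3$.
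\end{abstract}

\maketitle

\section{Introduction}

This paper is about singularity formation for the equation
\be\label{nls}
i\pa_tu+\Delta u+|u|^{\frac4d}u+\epsilon|u|^{p-1}u=0,\qquad u(0)=u_0\in H^1(\R^d),
\ee
where $d\in\{1,2,3\}$, $1<p<1+\frac4d$ and $\epsilon\in\{-1,0,1\}$. Let $[0,T)$ be the maximal forward interval of existence. If $T<\infty$, then $\|\nabla u(t)\|_2\to\infty$ as $t\uparrow T$, see \cite{Ca}. The flow preserves $\|u\|_2$, the momentum $\Mom(u)=\mathrm{Im}\int\bar u\nabla u$ and the energy
$$E(u)=E_c(u)-\frac{\epsilon}{p+1}\|u\|_{p+1}^{p+1},\qquad E_c(u)=\frac12\|\nabla u\|_2^2-\frac1{2+\frac4d}\|u\|_{2+\frac4d}^{2+\frac4d}.$$
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^{1+\frac4d}=0$. Blow up requires $\|u_0\|_2\ge\|Q\|_2$. Our aim is to list all blow up speeds under the sole assumption
\be\label{mass}
\|u_0\|_2<\|Q\|_2+\delta^*,
\ee
where $\delta^*=\delta^*(d,p)>0$ is small.

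\subsection{The mass critical problem}
Let $\epsilon=0$. At minimal mass, finite time blow up is pseudo-conformal, with speed $(T-t)^{-1}$ \cite{Me93}. The same speed occurs above the minimal mass \cite{BW,MRS}. A second regime is the log-log law
\be\label{loglog}
\|\nabla u(t)\|_2\sim\|\nabla Q\|_2\Big(\frac{\log|\log(T-t)|}{2\pi(T-t)}\Big)^{\frac12},
\ee
first constructed in \cite{Pe}. Merle and Rapha\"el \cite{MR03,MR04,MR05,MR05b,MR06,Ra} proved that a finite time blow up solution with \eqref{mass} satisfies either \eqref{loglog} or $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$. Their theory gives no upper bound in the second case. See \cite{KK} for recent lower bounds without restriction on the mass.

The theory of Merle and Rapha\"el rests on the following property. Write $(h,k)=\mathrm{Re}\int h\bar k$, $\Lambda=\frac d2+y\cdot\nabla$ and, for $h=h_1+ih_2$,
$$H(h)=\int|\nabla h|^2+\frac2d\int Q^{\frac4d-1}(y\cdot\nabla Q)\Big(\big(1+\tfrac4d\big)h_1^2+h_2^2\Big),\qquad \cN(h)^2=\int|\nabla h|^2+\int|h|^2e^{-|y|}.$$

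\smallskip\noindent{\bf Spectral property.} \emph{If $h\in H^1$, $h_1\perp Q,\Lambda Q,yQ$ and $h_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$, then $H(h)\gtrsim\cN(h)^2$.}\smallskip

It is proved in \cite{MR05} for $d=1$, and with numerical assistance in \cite{FMR} for $d=2,3$, see also \cite{YRZ}. \emph{We use it throughout.} Thus our results for $d=2,3$ depend on this numerical verification, while those for $d=1$ do not.

\subsection{The case $\epsilon=-1$}
A defocusing perturbation prevents blow up at minimal mass \cite{LMR}. Our first result is that it removes every regime but the log-log one.

\begin{theorem}[Classification for $\epsilon=-1$]\label{th1}
Let $\epsilon=-1$, $d\in\{1,2,3\}$, and assume \eqref{mass}. Then either $T=\infty$ and $u$ is bounded in $H^1$, or $T<\infty$ and \eqref{loglog} holds. The second case occurs for a nonempty open set of data.
\end{theorem}

\subsection{The case $\epsilon=1$}
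Set
$$\alpha=2-\frac{d(p-1)}2\in(0,2),\quad \sigma=\frac2{4-\alpha}\in\big(\tfrac12,1\big),\quad c_1=\|yQ\|_2^2,\quad c_2=\frac{\|Q\|_{p+1}^{p+1}}{p+1},\quad B=\Big(\frac{8c_2}{c_1}\Big)^{\frac12},$$
and $C(p)=(\sigma/B)^\sigma\|\nabla Q\|_2$. Le Coz, Martel and Rapha\"el \cite{LMR} constructed minimal mass solutions with $\|\nabla u(t)\|_2\sim C(p)(T-t)^{-\sigma}$; see \cite{Ma} for extensions. They asked whether these and the log-log solutions represent all types of blow up near the ground state. Our main result answers this question in dimension three, and for even solutions in dimension one.

\begin{theorem}[Classification for $\epsilon=1$]\label{th2}
Let $\epsilon=1$. Let $d=3$, or let $d=1$ and $u_0$ be even. Assume \eqref{mass} and $T<\infty$. Then exactly one of the following holds.

{\rm(i)} The solution satisfies the log-log law \eqref{loglog}.

{\rm(ii)} One has $\|\nabla u(t)\|_2\sim C(p)(T-t)^{-\sigma}$, and there exist $x_T\in\R^d$, $\gamma(t)\in\R$ and $u^*\in H^1$ such that, as $t\uparrow T$,
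\be\label{res}
u(t)-\frac{e^{i\gamma(t)}}{\la_T(t)^{d/2}}\,Q\Big(\frac{\cdot-x_T}{\la_T(t)}\Big)\to u^*\ \text{ in }L^2,\qquad \la_T(t)=\Big(\frac B\sigma(T-t)\Big)^\sigma.
\ee
If $d=1$, then $x_T=0$ and $u^*(0)=0$.
\end{theorem}

There is no further constraint on the residual profile $u^*$.

\begin{theorem}[Prescribed residual profile]\label{th3}
Let $\epsilon=1$, $d\in\{1,3\}$, and let $u^*\in H^1$ satisfy $\|Q\|_2^2+\|u^*\|_2^2<(\|Q\|_2+\delta^*)^2$. If $d=1$, assume that $u^*$ is even and $u^*(0)=0$. Then there is a solution as in Theorem \ref{th2}{\rm(ii)} with this $u^*$ and with $x_T=0$.
\end{theorem}

In the remaining cases we obtain the sharp lower bound.

\begin{proposition}\label{gap}
Let $\epsilon=1$, $d\in\{1,2,3\}$, and assume \eqref{mass} and $T<\infty$. Then either \eqref{loglog} holds, or $\liminf_{t\uparrow T}(T-t)^\sigma\|\nabla u(t)\|_2\ge C(p)$. The first case occurs for a nonempty open set of data.
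\end{proposition}

{\it Comments on the results.}\medskip

{\it 1. Rigidity in the energy space.} For other mass critical models, classifications of blow up speeds use decay of the data, as for gKdV \cite{MMR1}, or smoothness, as for the self-dual Chern--Simons--Schr\"odinger equation \cite{Ki}. Both models have a continuum of speeds in $H^1$ \cite{MMR3,MP,KKO}. Here there are only two speeds in all of $H^1$, with universal constants. Also, unlike in \cite{BW,MRS}, the profile $u^*$ in Theorem \ref{th3} need not be smooth or flat.\medskip

{\it 2. The main difficulty.} Outside the log-log regime, the scale $\la(t)$ behaves like the radius in a Kepler problem. The bubble can nearly collapse and then bounce. If it kept giving energy to the radiation, it could blow up after infinitely many bounces, at some other speed. We exclude this by proving that the radiation is bounded in $H^1$, without knowing that $\la$ is monotone. A quadratic correction of the energy (Lemma \ref{almost}) bounds the exchange by a local norm of the radiation, integrated against a singular weight in time. The virial identity makes this a Muckenhoupt $A_1$ weight (Lemma \ref{weights}), and we prove local decay with such weights along an arbitrary sequence of bounces (Lemma \ref{decay}).\medskip

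{\it 3. Earlier ideas.} Section \ref{s2} and Appendix \ref{appA} adapt the virial and flux arguments of \cite{MR03,Ra,MR06}. The profile in Section \ref{s3} is that of \cite{LMR} with one more parameter, as in \cite{Pe}, and the symplectic decomposition goes back to \cite{We,BP}. Theorem \ref{th3} uses the compactness scheme of \cite{Me90,RS,LMR}.\medskip

{\it 4. What is not proved.} We have no upper bound matching Proposition \ref{gap} for $d=2$, or for $d=1$ without symmetry. Section \ref{s5} uses the decay $|t|^{-3/2}$, which holds on $\R^3$ and on a half-line with a fixed Dirichlet endpoint. For $\epsilon=1$ we do not exclude growth in infinite time.

\subsection{Notation}
Let $f(z)=|z|^{4/d}z$, $g(z)=|z|^{p-1}z$, $V=df(Q)$ and $Lh=-\Delta h+h-Vh=L_+h_1+iL_-h_2$. With $\rho$ the radial solution of $L_+\rho=|y|^2Q$, we have
$$L_-Q=0,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q,$$
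$$(\Lambda Q,|y|^2Q)=-c_1,\qquad(\rho,Q)=c_1/2,\qquad(g(Q),\Lambda Q)=(2-\alpha)c_2.$$
The form $(\cdot,i\cdot)$ is nondegenerate on $\mathcal Z=\mathrm{span}_\R\{\rho,i|y|^2Q,\Lambda Q,iQ,\pa_jQ,iy_jQ\}$. Let $\Pi$ be the projection onto $\mathcal Z$ with kernel $(i\mathcal Z)^\perp$. It commutes with $iL$, and by \cite{We},
\be\label{coer}
(Lh,h)\gtrsim\|h\|_{H^1}^2\quad\text{if }\Pi h=0.
\ee
We often use $\|\jy^{-2}h\|_{H^1}\lesssim\cN(h)$ and $\int|h|^{2+4/d}\lesssim\|h\|_2^{4/d}\|\nabla h\|_2^2$. We fix a smooth radial cutoff $\chi$, equal to $1$ on $|y|\le1$ and to $0$ on $|y|\ge2$. Constants may depend on $d$ and $p$.

\section{The log-log alternative}\label{s2}

In this section $d\le3$ and $\epsilon=\pm1$. The conclusions of Theorems \ref{th1}, \ref{th2} and Proposition \ref{gap} are Galilean invariant, so we assume $\Mom(u)=0$.

\subsection{Decomposition and virial estimate}
Let $\Gamma=e^{-\pi/|b|}$ and $\Theta_b(y)=\int_0^{|y|}(1-b^2r^2/4)_+^{1/2}dr$, so that $e^{\Theta_b}=\Gamma^{-1/2}$ for $|y|\ge2/|b|$. We recall the profiles of \cite{MR03,MR04}, see also \cite{MR06}.

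\begin{lemma}\label{Qb}
For each small $\eta>0$ there is a $C^1$ family $Q_b=P_be^{-ib|y|^2/4}$, $|b|<b^*(\eta)$, with $Q_0=Q$ and $P_b\ge0$ radial and supported in $|y|\le2/|b|$, with the following properties. The error $\Psi_b=E_c'(Q_b)+Q_b-ib\Lambda Q_b$ vanishes for $|y|\le2(1-\eta)/|b|$. As $b\to0$,
$$\sum_{k\le3}\|e^{(1-C\eta)\Theta_b}\nabla^k(Q_b-Q)\|_\infty+\sum_{k\le2}\|e^{(1-C\eta)\Theta_b}\nabla^k(\pa_bQ_b+\tfrac i4|y|^2Q)\|_\infty\to0,$$
and $\|Q_b\|_2^2-\|Q\|_2^2\sim d_0b^2$ with $d_0>0$.
\end{lemma}

Fix a small absolute constant $\kappa>0$, and then $\eta$ so small that
\be\label{psi}
\|\jy^{10}\Psi_b\|_{H^1}=o(\Gamma^{\frac{1-\kappa}2}),\qquad P_be^{\Theta_b}\le\Gamma^{-\kappa}\qquad\text{as }b\to0.
\ee
Let $\delta>0$ be small. Conservation of energy gives $E_c(u)=o(\|\nabla u\|_2^2)$ when $\|\nabla u\|_2$ is large. We may therefore use the variational characterization of $Q$ and the implicit function theorem as in \cite{MR03,Ra}. If $\delta^*$ is small, then whenever $\|\nabla u(t)\|_2$ exceeds a threshold depending on $\delta$ and on a bound for $|E|=|E(u_0)|$, we can write
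$$u(t,x)=\la^{-\frac d2}e^{i\gamma}(Q_b+\eps)(y),\quad y=\frac{x-\bar x}\la,\qquad |b|+\|\eps\|_{H^1}+\la+\la^{2-\alpha}|E|\le\delta,$$
with $C^1$ parameters and
\be\label{orth1}
(\eps,\Lambda Q_b)=(\eps,yQ_b)=(\eps,i\Lambda Q_b)=(\eps,i\Lambda^2Q_b)=0.
\ee
Set $ds=dt/\la^2$, $\cN=\cN(\eps)$, $m=(\frac{\la_s}\la+b,\frac{\bar x_s}\la,\gamma_s-1)$ and
$$\cR^2=\cN^2+\la^\alpha+\Gamma^{1-\kappa},\qquad\tl=\la\exp\big((\eps,|y|^2Q)/c_1\big).$$
In this section $o(1)$ tends to zero with $|b|+\cN+\la+\la^{2-\alpha}|E|$. In particular it is small with $\delta$.

\begin{lemma}\label{vir}
We have $|m|\lesssim\cR$, $|b_s|\lesssim\cR^2$ and
\be\label{virial}
\frac{\tl_s}{\tl}=-b+o(\cR),\qquad b_s\ge c\,\cN^2-\frac\alpha2\epsilon B^2\la^\alpha-o(\cR^2).
\ee
If $b\to0$ and $\la\to0$ as $s\to\infty$, then $\cN\to0$, and so $\la\|\nabla u\|_2\to\|\nabla Q\|_2$.
\end{lemma}

\begin{proof}
With $\mu=\epsilon\la^\alpha$, the function $v=Q_b+\eps$ satisfies
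\be\label{eqv}
iv_s=E_c'(v)+v-ib\Lambda v-\mu g(v)+im_1\Lambda v+im_2\cdot\nabla v+m_3v.
\ee
Let $Y$ be $|y|^2Q$ or one of the test functions in \eqref{orth1}, and let $Y_0$ be its value at $b=0$. Then
$$\frac d{ds}(\eps,Y)=\big(-iL\eps+m_1\Lambda Q+m_2\cdot\nabla Q-im_3Q+\tfrac i4b_s|y|^2Q,\,Y_0\big)+o(\cR+|m|+|b_s|).$$
The conditions \eqref{orth1} give a triangular system, so $|m|+|b_s|\lesssim\cR$. For $Y=|y|^2Q$ the right side is $-c_1m_1+o(\cR)$, which proves the estimate on $\tl$. Zero momentum gives $(\eps_2,\nabla Q)=O(\delta\cN)+o(\cR)$, and then $Y=yQ_b$ gives $m_2=O(\delta\cN)+o(\cR)$.

Conservation of energy reads $E_c(v)=c_2\mu+o(\la^\alpha)$. The scaling identity $(E_c'(h),\Lambda h)=2E_c(h)$ gives $2E_c(Q_b)=(\Psi_b,\Lambda Q_b)$, and \eqref{orth1} gives $(E_c'(Q_b),\eps)=(\Psi_b-Q_b,\eps)$. Hence $(\eps_1,Q)=o(\cR)$. All the scalar products in the spectral property are now $O(\delta\cN)+o(\cR)$, so $H(\eps)\ge c\,\cN^2-o(\cR^2)$.

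Pair \eqref{eqv} with $\Lambda Q_b$. By \eqref{orth1}, the terms $v$ and $i\Lambda v$ do not contribute, and
$$-\Big(\frac{c_1}4+o(1)\Big)b_s=\Phi(v)+2E_c(v)-(2-\alpha)c_2\mu+O(\delta\cN^2)+o(\cR^2),$$
where $\Phi(v)=(E_c'(v),\Lambda Q_b)-2E_c(v)$. By the scaling identity and its derivative, $\Phi(Q_b)=0$ and
$$\Phi'(Q_b)\eps=(\Lambda E_c'(Q_b),\eps)=(\Lambda\Psi_b,\eps)=o(\cR^2).$$
At $b=0$ the quadratic part of $\Phi$ is $-H(\eps)$. Since $f\in C^{2,1/3}_{\rm loc}$, the remainder is $O(\delta\cN^2)+o(\cN^2)$. Thus
$$\Big(\frac{c_1}4+o(1)\Big)b_s=H(\eps)-\alpha c_2\mu+O(\delta\cN^2)+o(\cR^2),$$
which gives both estimates on $b_s$.

If $b,\la\to0$, then $\int_s^{s+1}\cN^2\to0$ by \eqref{virial}. The quantity $\int e^{-\jy}|\eps|^2$ has a bounded derivative, so it tends to zero. Expanding $E_c(v)\to0$ then gives $\|\nabla\eps\|_2\to0$.
\end{proof}

\subsection{The trapped regime}
Set $z=b\tl^{-\alpha/2}$ and $\ell=\tl|b|^{-1/2}$. By \eqref{virial},
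\be\label{z}
\tl^{\frac\alpha2}z_s\ge c\,\cN^2+\frac\alpha2\tl^\alpha\big(z^2-\epsilon B^2+o(1+z^2)\big).
\ee
If $|z|\ge2B$, then \eqref{virial} also gives $b_s\ge c\cR^2-b^2/3$. Hence
\be\label{ell}
z_s\gtrsim|bz|,\qquad\mathrm{sgn}(b)\frac{\ell_s}\ell\le-\frac{|b|}2,\qquad\tl\le\ell\lesssim\tl^{\frac12}\qquad\text{if }|z|\ge2B.
\ee

\begin{lemma}\label{trap}
There is $\la_0>0$, depending on a bound for $|E|$, such that if
\be\label{entry}
\la(t_0)<\la_0\quad\text{and}\quad z(t_0)>2B
\ee
at some time $t_0$, then $T<\infty$ and \eqref{loglog} holds.
\end{lemma}

\begin{proof}
By \eqref{ell}, $z$ increases and $\la\lesssim\la_0^{1/2}$ after $t_0$. For small $\la_0$ the decomposition therefore persists on $[t_0,T)$. The variable $s$ tends to infinity: this is clear if $T=\infty$, and follows from $|\la_s/\la|\lesssim1$ and $\la\to0$ otherwise. Since $b_s\ge-b^2/3$, so does $\tau=\int b\,ds$. By \eqref{ell}, $z\gtrsim e^{c\tau}$ and $\la\lesssim e^{-\tau/2}$. Then \eqref{virial} gives $\frac d{d\tau}\log b\ge-Ce^{-2c\tau}-b^2$, so $b\gtrsim\tau^{-1/2}$ for large $\tau$. Consequently $T-t_0=\int\la^2b^{-1}d\tau<\infty$ and
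\be\label{expsmall}
b>0,\qquad b|\log\la|\to\infty.
\ee
We deduce \eqref{loglog} from \eqref{expsmall} in Appendix \ref{appA}.
\end{proof}

By continuity of the flow, \eqref{entry} is an open condition on $u_0$. It holds for $u_0=\beta\la^{-d/2}Q_b(x/\la)$ when $b>0$ is small, $\la$ is small depending on $b$, and $\beta=1+o(b)$ is chosen so that $E(u_0)=0$.

\subsection{Proof of Theorem \ref{th1}}
Let $\epsilon=-1$ and suppose that \eqref{entry} never holds. Consider a connected component of $\{t:\la(t)<\la_0\}$. At its left endpoint $t_0$, either $t_0=0$ or $\la(t_0)=\la_0$. By \eqref{z}, $z_s\gtrsim\la^{-\alpha/2}\cR^2\ge\cR$ on this component. While $z\le-2B$, the function $\ell$ increases, so $\la\gtrsim\la(t_0)^2$. Afterwards $|z|\le2B$, so $|\la_s/\la|\lesssim\cR\lesssim z_s$, and $\log\la$ changes by a bounded amount. Hence $u$ is bounded in $H^1$, and global.\qed

\subsection{Proof of Proposition \ref{gap}}\label{pgap}
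Let $\epsilon=1$, $T<\infty$, and suppose that \eqref{entry} never holds. Since $\la\to0$, \eqref{ell} shows that $z$ exceeds $-2B$ at some time close to $T$, and at all later times. So $|z|\le2B$ near $T$, and $\cN\to0$ by Lemma \ref{vir}. By \eqref{z},
$$|\la_s/\la|\lesssim\cR\le\la^{-\frac\alpha2}\cR^2\lesssim z_s+C\la^{\frac\alpha2}.$$
Therefore $\int^\infty\la^{\alpha/2}ds=\infty$. On every $s$-interval $I$ with $\int_I\la^{\alpha/2}ds=1$, the scale $\la$ is comparable to a constant $\la_I$, and
\be\label{avg}
|I|\approx\la_I^{-\frac\alpha2},\qquad\int_I\cR^2ds\lesssim\la_I^{\frac\alpha2},\qquad\int_I\cR\,ds\lesssim1.
\ee
If $\limsup z>B$, then \eqref{z} would drive $z$ beyond $2B$. Hence $\limsup z\le B$. Since $1/\sigma=2-\alpha/2$,
$$-(\tl^{1/\sigma})_t\le B/\sigma+o(1)(1+\la^{-\frac\alpha2}\cR)\qquad\text{as }t\uparrow T.$$
Summing \eqref{avg} over consecutive intervals gives $\int_t^T\la^{-\alpha/2}\cR\,dt\lesssim T-t$. Thus $\la\le(1+o(1))\la_T$, which is the claim.\qed

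\section{The blow up profile and the modulation equations}\label{s3}

In Sections \ref{s3}--\ref{s6}, $\epsilon=1$ and $d\in\{1,3\}$. If $d=1$, all functions are even and the parameters $\bar x,\xi$ are zero. The letters $\la,b,\gamma,\bar x,\eps,s,\cN$ now refer to a finer decomposition.

\subsection{Blow up profile}
Fix an integer $K>20/\alpha$, and write $\ba=(a,b,\mu)\in\R^3$.

\begin{lemma}\label{prof}
There are a real polynomial $\mathcal A(\ba)=O(|\ba|^2)$ and a smooth function $P(\ba,y)$, radial in $y$, with $|P-Q|\le Q/2$ and all derivatives $O(\jy^CQ)$, such that
$$\Psi=i\big(\mathcal A\pa_a+(a-b^2)\pa_b-\alpha b\mu\pa_\mu\big)P+\Delta P-P+f(P)+\mu g(P)+\frac a4|y|^2P$$
and its first derivatives in $(\ba,y)$ are $O(|\ba|^K\jy^CQ)$ for $|\ba|\le1$. Moreover
$$P=Q+\frac a4\rho+\mu L_+^{-1}Q^p+O\big((|a|+b^2+|\mu|)^{\frac32}\jy^CQ\big).$$
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the space of smooth radial functions whose derivatives are all $O(\jy^CQ)$. Recall from \cite[Section 1.4]{LMR} that $L_+\mathcal Y=\mathcal Y$ and $L_-\mathcal Y=\mathcal Y\cap Q^\perp$. Give weight $1$ to $b$ and weight $2$ to $a$ and $\mu$. We solve $\Psi=0$ in formal series $Q+\sum_{n\ge2}P_n$ and $\sum_{n\ge3}\mathcal A_n$, where $P_n$ and $\mathcal A_n$ are polynomials of weight $n$ with coefficients in $\mathcal Y$ and $\R$. At weight $2$ we take $P_2=\frac a4\rho+\mu L_+^{-1}Q^p$. At weight $n\ge3$ the equation is $LP_n=\frac i4\mathcal A_n\rho+F_n$, where $F_n$ has coefficients in $\mathcal Y$ and depends only on earlier terms. Since $(\rho,Q)\ne0$, we can choose $\mathcal A_n$ so that the imaginary part of the right side is orthogonal to $Q$, and then solve for $P_n$.

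Truncate both series at $n=2K+2$ and set $P=Q\big(1+\varsigma(\sum P_n/Q)\big)$, where $\varsigma:\mathbb C\to\mathbb C$ is smooth, compactly supported, bounded by $\frac12$ and equal to the identity near $0$. The derivatives of $\Psi$ are $O(\jy^CQ)$, and its Taylor series at $\ba=0$ has no term of degree $\le K+1$. Taylor's formula concludes.
\end{proof}

For $\cP=(a,b,\la,\gamma,\bar x,\xi)$, put $\mu=\la^\alpha$ and
$$R(\cP)(x)=\la^{-\frac d2}e^{i\gamma+i\xi\cdot y-ib|y|^2/4}P(\ba,y),\qquad y=\frac{x-\bar x}\la.$$
Let $\theta^2=|a|+b^2+\mu+|\xi|^2$. Since $Q$ is a critical point of $E_c+\frac12\|\cdot\|_2^2$ with Hessian $L$,
\be\label{ME}
\begin{aligned}
M&:=\|R\|_2^2-\|Q\|_2^2=\tfrac14c_1a-(2-\alpha)c_2\mu+O(\theta^3),\\
\Sigma&:=\la^2E(R)+\tfrac12M=\tfrac18c_1b^2+\tfrac12\|Q\|_2^2|\xi|^2-c_2\mu+O(\theta^3).
\end{aligned}
\ee
Both are smooth functions of $(\ba,\xi)$. With $ds=dt/\la^2$, define
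$$\Mod=\Big(a_s-\mathcal A,\ b_s+b^2-a,\ \frac{\la_s}\la+b,\ \gamma_s-1-|\xi|^2,\ \frac{\bar x_s}\la-2\xi,\ \xi_s+b\xi\Big),$$
and write the system $\Mod=0$ as $\cP_t=\cV(\cP)$. A direct computation for $\xi=0$, followed by a Galilean transformation, gives
\be\label{inv}
-iE'(R)=\cV\cdot\pa_\cP R+\mathcal E,
\ee
where $\mathcal E$ is obtained from $R$ by replacing $P$ with $i\la^{-2}\Psi$.

\subsection{Modulation equations}
We consider solutions of the form
\be\label{dec}
u=R(\cP(t))+\tu,\qquad\tu=\la^{-\frac d2}e^{i\gamma}\eps(s,y),\qquad(\tu,i\pa_{\cP_j}R)=0\ \text{ for all }j,
\ee
with $\|\eps\|_2\le2\delta$ and $|\ba|+|\xi|+\cN$ small, where $\cN=\cN(\eps)$. After rescaling, and multiplication by $\la$ for the derivatives in $\la$ and $\bar x$, the functions $\pa_{\cP_j}R$ are close to a basis of $\mathcal Z$. So the normalized matrix $(\pa_{\cP_k}R,i\pa_{\cP_j}R)$ has a bounded inverse. In particular the orthogonality conditions can be achieved by a change of size $O(\cN)$ in the normalized parameters.

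Let $\omega=\jy^{-4}$. For $d=3$, set $\|h\|_X=\|\omega h\|_3$ and $\|h\|_{X'}=\|h/\omega\|_{3/2}$. For $d=1$, set $\|h\|_X=\|\omega h\|_\infty$, and let $\|h\|_{X'}$ be the total variation of the measure $h/\omega$. Put
$$\nu=\|\eps\|_X,\qquad\vartheta=|\ba|+|\xi|+\nu.$$
The H\"older and Sobolev inequalities give
\be\label{interp}
\|\omega^{\frac32}\eps\|_2\lesssim\nu\lesssim\cN\lesssim\|\nabla\eps\|_2+\nu,\qquad\nu^2\lesssim\|\omega^{\frac32}\eps\|_2\,\cN.
\ee

\begin{lemma}\label{mod}
We have $|\Mod|\lesssim\nu^2+|\ba|^K$, $|\xi|\lesssim\la|\Mom(u)|+\delta\cN$, and
\be\label{en}
\la^2\big(E(u)-E(R)\big)=\big(\tfrac12+O(\delta)\big)\|\nabla\eps\|_2^2+O(\nu^2+\la^2+|\ba|^K).
\ee
\end{lemma}

\begin{proof}
By \eqref{inv}, $\tu_t=-iE''(R)\tu+i\,\mathrm{NL}+\mathcal E-(\cP_t-\cV)\cdot\pa R$, where $\mathrm{NL}$ is the remainder in the first order Taylor expansion of $f+g$ at $R$. Differentiating \eqref{inv} in $\cP_j$ gives
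$$-iE''(R)\pa_jR=\cV\cdot\pa\pa_jR+\pa_j\cV\cdot\pa R+\pa_j\mathcal E.$$
Now differentiate $(\tu,i\pa_jR)=0$ in time. By the symmetry of $E''(R)$ and \eqref{dec},
$$\sum_k(\cP_t-\cV)_k\big[(\pa_kR,i\pa_jR)-(\tu,i\pa_k\pa_jR)\big]=(i\,\mathrm{NL}+\mathcal E,i\pa_jR)-(\tu,i\pa_j\mathcal E).$$
For $w\neq0$ we have $|g(w+h)-g(w)-dg(w)h|\lesssim|w|^{p-2}|h|^2+1_{p>2}|h|^p$, and similarly for $f$. Since $|P|\approx Q$ and the test functions are $O(\jy^CQ)$, the right side is $O(\nu^2+|\ba|^K)$ after normalization. This bounds $\Mod$.

By \eqref{dec}, $\la\Mom(u)=\|P\|_2^2\,\xi+\Mom(\eps)$, which bounds $\xi$. In the expansion of $E(R+\tu)$, the linear term is $(i\mathcal E,\tu)$ by \eqref{inv} and \eqref{dec}. The terms containing $R$ and at least quadratic in $\tu$ are $O(\nu^2/\la^2)$. The rest is $E(\tu)$, in which $|\tu|^{p+1}\le|\tu|^2+|\tu|^{2+4/d}$. This gives \eqref{en}.
\end{proof}

Set $G=(f+g)(\tu)$ if $d=3$, and $G=(1-\chi(x/\la))(f+g)(\tu)$ if $d=1$. By Lemma \ref{mod}, the equation of the radiation takes the form
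\be\label{rad}
\begin{gathered}
i\tu_t+\Delta\tu=-F-G,\qquad F=\la^{-\frac d2-2}e^{i\gamma}(V\eps+F_1)(y),\\
|F_1|\lesssim e^{-c|y|}\big(\vartheta|\eps|+|\eps|^2+\nu^2+|\ba|^K\big).
\end{gathered}
\ee
Here we used $|\eps|\le1$ when $d=1$. In particular $\|F_1\|_{X'}\lesssim\vartheta\nu+|\ba|^K$. Since $G$ is a real multiple of $\tu$, the local conservation of mass gives
\be\label{locmass}
\Big|\frac d{ds}\|\omega^{\frac32}\eps\|_2^2\Big|\lesssim\nu\cN+|\ba|^K.
\ee

\subsection{Corrected mass and energy}
The next two lemmas concern the linearized flow. They are proved in Appendix \ref{appB}.

\begin{lemma}\label{K}
There is a symmetric real-linear operator $\cK$ such that $\|h\|_2^2+(\cK h,h)$ is conserved by $ih_s=Lh$, and $|(\cK h,k)|\lesssim\|e^{-\jy/4}h\|_2\|e^{-\jy/4}k\|_{H^{-1}}$.
\end{lemma}

\begin{lemma}\label{lin}
If $ih_s=Lh+F$ on $I=[s_0,s_1]$ and $h(s_0)=0$, then, with a constant independent of $I$,
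$$\|h\|_{L^2(I,X)}\lesssim\|F\|_{L^2(I,X')}+\|\Pi h\|_{L^2(I,X)}.$$
\end{lemma}

\begin{lemma}\label{almost}
Let $\tilde M=M-(\cK\eps,\eps)$ and $\tilde E=E(R)+\frac12\la^{-2}(\cK\eps,\eps)$. Then
$$|\tilde M_s|+\la^2|\tilde E_s|\lesssim\vartheta\nu^2+|\ba|^K.$$
\end{lemma}

\begin{proof}
Since $(\tu,R)=0$, we have $\tilde M=\|u\|_2^2-\|Q\|_2^2-\|\eps\|_2^2-(\cK\eps,\eps)$. By \eqref{rad} and Lemma \ref{K},
$$\tilde M_s=-2(\eps,iF_1)-2(\cK\eps,\eps_s+iL\eps).$$
The function $\eps_s+iL\eps$ is the sum of $\frac{\la_s}\la\Lambda\eps+\frac{\bar x_s}\la\cdot\nabla\eps-i(\gamma_s-1)\eps$, whose coefficients are $O(\vartheta)$, of $iF_1$, and of a term bounded by $|f(\eps)|+\mu|g(\eps)|$. Each has weighted $H^{-1}$ norm $O(\vartheta\nu+|\ba|^K)$; for $d=3$ use $L^{6/5}\subset H^{-1}$ and $\frac73\cdot\frac65<3$. This bounds $\tilde M_s$.

Consider the one-form $\la^2dE(R)+\frac12dM=d\Sigma-(2\Sigma-M)\,d\la/\la$ on the space of parameters. By \eqref{ME}, its coefficients in $da,db,d\la/\la,d\xi$ are $O(\vartheta)$. By \eqref{inv}, its value on $\la^2\cV$ is $O(|\ba|^K)$. Hence
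$$|\la^2E(R)_s+\tfrac12M_s|\lesssim\vartheta|\Mod|+|\ba|^K.$$
The expression on the left equals $\la^2\tilde E_s+\frac12\tilde M_s+O(\vartheta\nu^2)$, which concludes.
\end{proof}

\section{Classification and existence assuming uniform estimates}\label{s4}

\subsection{Uniform estimates}
Let $D=\cN/\la$, so that $\|\nabla\tu\|_2\le D$. We work under the rough bound
\be\label{rough}
|\ba|+|\xi|^2+\cN^2\le C_0\la^{\frac\alpha2},
\ee
where $C_0\ge4+2B$. The following proposition is proved in Sections \ref{s5} and \ref{s6}. It places no restriction on the oscillations of $\la$.

\begin{proposition}\label{main}
Given $C_0$, for every small $\delta$ there is $\la^*>0$ with the following property. Let \eqref{dec} and \eqref{rough} hold on $J=[t_0,t_1]$, with $|J|\le\delta$ and $\bl:=\max_J\la\le\la^*$. Let $D_*$ be a number such that
\be\label{hyp}
\max_JD\le D_*,\qquad D(t_0)+1+|E(u)|^{\frac12}+|\Mom(u)|\le\delta D_*,\qquad D_*\bl^{1-\frac\alpha4}\le C_0/\delta.
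\ee
Then $D(t_1)\le D_*/2$ and $|M(t_1)-M(t_0)|\lesssim\bl^2D_*^2$.
\end{proposition}

\subsection{Proof of Theorem \ref{th2} assuming Proposition \ref{main}}
Suppose that \eqref{loglog} fails. We are then in the situation of Section \ref{pgap}.

\emph{Step 1: the rough bound.} We keep the notation $\cR$ for the quantity of Section \ref{s2}. It tends to zero and dominates the parameter $b$ of that section. Starting from $a=b=\xi=0$, we obtain near $T$ a decomposition \eqref{dec} with an equivalent scale $\la$, and with $|\ba|+|\xi|+\cN\lesssim\cR$. Eliminating $M$ in \eqref{ME} gives
\be\label{ER}
\la^2E(R)=\tfrac18c_1(b^2-a)-\tfrac\alpha2c_2\mu+\tfrac12\|Q\|_2^2|\xi|^2+O(\theta^3).
\ee
With \eqref{en}, this yields $|a|\lesssim\cR^2$. By Lemma \ref{mod} and \eqref{locmass}, the $s$-derivatives of $a$, $b$ and $\|\omega^{3/2}\eps\|_2^2$ are then $O(\cR^2)$. Each interval $I$ in \eqref{avg} contains a time at which $\cR\lesssim\la^{\alpha/2}$. Integrating from this time, we get $|a|+|b|+\|\omega^{3/2}\eps\|_2^2\lesssim\la^{\alpha/2}$ on $I$. Now \eqref{en}, \eqref{ER} and \eqref{interp} give $\cN^2+|\xi|^2\lesssim\la^{\alpha/2}$. So \eqref{rough} holds near $T$, with $C_0$ depending only on $d$ and $p$. We fix $\delta$, and then $\delta^*$, accordingly.

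\emph{Step 2: $D$ is bounded.} Otherwise, for arbitrarily large $D_*$ there are intervals $[t_0,t_1]$ arbitrarily close to $T$ on which $\delta D_*/2\le D\le D_*$, with $D(t_0)=\delta D_*/2$ and $D(t_1)=D_*$. By \eqref{rough}, $\la D\le C_0^{1/2}\la^{\alpha/4}$, so \eqref{hyp} holds. This contradicts Proposition \ref{main}.

\emph{Step 3: the speed.} Constants may now depend on $u$. Apply Proposition \ref{main} on $[t,t']$ with a fixed large $D_*$, and let $t'\uparrow T$. Since $M(t')\to0$, we get $|M(t)|\lesssim\max_{[t,T)}\la^2$. Lemma \ref{mod} gives $E(R)=O(1)$, $\xi=O(\la)$ and $\Mod=O(\la^2)$. At any time with $\la(t)=\max_{[t,T)}\la$, we thus have $|M|+|\Sigma|\lesssim\la^2$. At such a time \eqref{ME} gives
\be\label{law}
a=O(\la^\alpha),\qquad b^2=(B^2+o(1))\la^\alpha,\qquad\la_s/\la=-(1+o(1))b,
\ee
where $o(1)\to0$ with $\la$. In particular $\la_s\ne0$. So for $t$ close to $T$ the maximum of $\la$ on $[t,T)$ is not attained at an interior point, and must be attained at $t$. Therefore $\la$ decreases and \eqref{law} holds at all times close to $T$. This gives $(\la^{1/\sigma})_t\to-B/\sigma$. Hence $\la\sim\la_T$ and $\|\nabla u\|_2\sim C(p)(T-t)^{-\sigma}$.

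\emph{Step 4: the residual profile.} We have $|\bar x_t|\lesssim1$, so $\bar x=x_T+O(T-t)=x_T+o(\la)$. The function $\tu$ is bounded in $H^1$. By \eqref{rad}, $\|F\|_{6/5}\lesssim1$ if $d=3$ and $\|F\|_1\lesssim\la^{-1/2}$ if $d=1$. So $\|\tu_t\|_{H^{-1}}\lesssim\la^{-1/2}$, which belongs to $L^2_t$ as $\sigma<1$. By interpolation,
\be\label{holder}
\|\tu(t)-\tu(t')\|_2\lesssim|t-t'|^{\frac14}.
\ee
Thus $\tu$ converges in $L^2$, and weakly in $H^1$, to some $u^*$, and \eqref{res} follows. If $d=1$, then $|\tu(t,0)|\lesssim\la^{1/2}D\to0$, so $u^*(0)=0$.\qed

\subsection{Proof of Theorem \ref{th3} assuming Proposition \ref{main}}
By the symmetry $u(t)\mapsto\bar u(-t)$, it suffices to construct a solution on some $(0,\tau]$ with the required behavior as $t\downarrow0$. We may assume that $\delta^*$ is so small that $\|u^*\|_2\le\delta$.

Let $\la_n\to0$. At $t=0$, take $\la=\la_n$ and $\gamma=\bar x=\xi=0$. By \eqref{ME} and the implicit function theorem in the variables $a/\mu$ and $b/\sqrt\mu$, we can choose $a=O(\mu)$ and $b\sim-B\sqrt\mu$ so that $M=E(R)=0$. Hardy's inequality gives $\cN(\la_n^{d/2}u^*(\la_n\cdot))\lesssim\la_n\|\nabla u^*\|_2$; for $d=1$ this uses $u^*(0)=0$. Add to $u^*$ a combination of the normalized $\pa_{\cP_j}R$, with coefficients $O(\la_n)$, to obtain $\tu_n(0)$ satisfying \eqref{dec}. Let $u_n$ be the solution with data $R+\tu_n(0)$. Then $\tu_n(0)\to u^*$ in $L^2$, and $D(0)$, $E(u_n)$ and $\Mom(u_n)$ are bounded. Fix $D_*$ satisfying the second condition in \eqref{hyp} for all $n$.

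Let $\tau$ be small depending on $D_*$, and let $n$ be large. Suppose that \eqref{dec}, \eqref{rough}, $D\le D_*$ and $b\le-\frac B2\la^{\alpha/2}$ hold on $[0,t]\subset[0,\tau]$. Then $(\la^{1/\sigma})_t\approx1$, so $\la$ is increasing and small. Proposition \ref{main} gives $D(t)\le D_*/2$ and $M(t)=O(\la(t)^2)$. As in Step 3 above, \eqref{law} follows. Also $\|\eps\|_2^2=\|\tu_n(0)\|_2^2-M$. All the assumptions are strictly improved, so they hold on $[0,\tau]$. Uniformly in $n$, we obtain $(\la^{1/\sigma})_t=B/\sigma+o(1)$, $|\bar x|\lesssim t$, $\|\tu_n\|_{H^1}\lesssim1$ and \eqref{holder}.

Along a subsequence the parameters converge locally uniformly on $(0,\tau]$, the phase being taken modulo $2\pi$, and $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t$. The limit is a solution of \eqref{nls} in $L^\infty_{\rm loc}((0,\tau],H^1)$, hence a strong solution by uniqueness \cite{Ca}. It satisfies $\la\sim(Bt/\sigma)^\sigma$, $\|u-R\|_{H^1}\lesssim1$ and $\|u-R-u^*\|_2\lesssim t^{1/4}$. Letting $t\downarrow0$ gives $\|u\|_2^2=\|Q\|_2^2+\|u^*\|_2^2$.\qed

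\section{Weighted local decay of the radiation}\label{s5}

We assume the hypotheses of Proposition \ref{main}. We will choose a large constant $S$ depending on $C_0$, then $\delta$, then $\la^*$. Implicit constants may depend on $C_0$, but not on $S$, $\delta$, $D_*$ or $J$. Now $o(1)$ tends to zero with $\la^*$, for fixed $S$ and $\delta$. By \eqref{rough}, \eqref{hyp} and Lemma \ref{mod},
\be\label{basic}
|\ba|^K\le\la^{10},\quad\vartheta+\bl D_*+|(\la^2)_t|=o(1),\quad|(\la^{1/\sigma})_t|\lesssim1,\quad|\xi|+\nu\lesssim\la D_*.
\ee
We measure functions of $x$ at time $t$ by
$$|h|_t=\la^{\frac{d-3}2}\|h(\bar x+\la\,\cdot)\|_X,\qquad|h|'_t=\la^{\frac{d+1}2}\|h(\bar x+\la\,\cdot)\|_{X'},$$
and set $q=|\tu|_t=\la^{-3/2}\nu$. By \eqref{rad}, $|F|'_t\lesssim q+\la^8$.

\subsection{Two weights}
With $\la_1=\la(t_1)$, define on $J$
$$W_1=D_*+\la^{\frac\alpha2-1},\qquad W_2=\la_1^{\frac12}(S\la_1^2+t_1-t)^{-\frac34},$$
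and extend them by zero. Note that $\vartheta\lesssim\la W_1$. For $N\in2^{\mathbb Z}$, let $[W]_N$ be the supremum of the averages of $W$ over intervals of length $N^{-2}$.

\begin{lemma}\label{weights}
For $W\in\{W_1,W_2\}$ and $t,t'\in J$:

{\rm(a)} $W(t)\approx W(t')$ if $|t-t'|\le3S\la(t)^2$;

{\rm(b)} $|I|^{-1}\int_IW\lesssim W(t)\lesssim\la(t)^{-1}$ for every interval $I$ containing $t$;

{\rm(c)} $\sum_N(N[W]_N)^{1/2}\min(1,D_*/N)\lesssim D_*$.
\end{lemma}

\begin{proof}
Part (a) and the bound $W\lesssim1/\la$ follow from $(\la^2)_t=o(1)$ and $\bl D_*=o(1)$. For $W_2$, the rest of (b) is elementary since $\frac34<1$, and (c) follows from $[W_2]_N\lesssim N\min((N\la_1)^{1/2},(N\la_1)^{-1})$.

We turn to $W_1$. By \eqref{en}, $|E(R)|\lesssim D_*^2$. Since $b^2\lesssim\mu$, \eqref{ER} gives first $\theta^2\lesssim\mu+\la^2D_*^2$, and then $a-b^2\le-c\mu+C\la^2D_*^2$. By Lemma \ref{mod},
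$$b_t\le-c\la^{\alpha-2}+CD_*^2.$$
For $t\in I\subset J$, it follows that $\int_I\la^{\alpha-2}\lesssim D_*^2|I|+\sup_I\la^{\alpha/2}$. If $|I|\ge c\la(t)^{1/\sigma}$, then $\sup_I\la\lesssim|I|^\sigma$ by \eqref{basic}. Since $\sigma\alpha/2=2\sigma-1$, the Cauchy--Schwarz inequality gives
$$|I|^{-1}\int_IW_1\lesssim D_*+|I|^{\sigma-1}\lesssim W_1(t).$$
If $|I|\le c\la(t)^{1/\sigma}$ with $c$ small, then $\la\approx\la(t)$ on $I$, so the average is comparable to $W_1(t)\lesssim D_*+|I|^{\sigma-1}$. This proves (b), and also $[W_1]_N\lesssim D_*+N^{2-2\sigma}$. Part (c) follows because $\frac12<\sigma<1$ and $D_*\ge1$.
\end{proof}

\subsection{The local decay estimate}

\begin{lemma}\label{decay}
For $W\in\{W_1,W_2\}$, we have $\int_JWq^2dt\lesssim\delta^2D_*^2$.
\end{lemma}

\begin{proof}
Let $Y$ be the Strichartz norm of $\tu$ in $L^{32/15}(J,L^{16/3})$ if $d=3$, and in $L^4(J,L^\infty)$ if $d=1$. We prove the lemma assuming $Y^{4/d}\le\delta$, and then show that $Y\lesssim\delta$. The hypotheses of Proposition \ref{main} pass to every interval $[t_0,t]\subset J$, so a continuity argument removes the assumption. We write $\cG\mathsf F$ for the solution of $ih_t+\Delta h=-\mathsf F$ with $h(t_0)=0$.

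\smallskip\emph{Step 1: the wave generated by the data and by $G$.} We have $|df(z)|+|dg(z)|\lesssim1+|z|^{4/d}$ and $|J|\le\delta$. By H\"older's inequality, $G$ and $\nabla G$ have norms $O(\delta)$ and $O(\delta D_*)$ in $L^1L^2+L^{8/5}L^{4/3}$ if $d=3$, and in $L^1L^2$ if $d=1$.

If $d=3$, let $w=e^{i(t-t_0)\Delta}\tu(t_0)+\cG G$ and $q_0=\|w\|_\infty+\la^8$.

If $d=1$, let $\la_{\rm in}=\la(t_0)$ and $w^0=\tu(t_0,0)\chi(x/\la_{\rm in})\chi((t-t_0)/\la_{\rm in}^2)$. Let $w^D$ be the even function which solves $iw^D_t+w^D_{xx}=-G$ on $x>0$, with $w^D(t,0)=0$ and $w^D(t_0)=(\tu-w^0)(t_0)$. The data and the source vanish at $x=0$. Set $w=w^D+w^0$ and
$$q_0=\|w^D/x\|_\infty+\la_{\rm in}^{-\frac12}D(t_0)1_{t\le t_0+2\la_{\rm in}^2}+\la^8.$$
Note that $w^D/|x|$ is a radial solution of the inhomogeneous Schr\"odinger equation on $\R^3$. This correspondence preserves the $L^2$ and $\dot H^1$ norms, up to a constant.

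We claim that
\be\label{q0}
\int_JWq_0^2\,dt\lesssim\delta^2D_*^2.
\ee
On $\R^3$, the kernel of $e^{it\Delta}$ localized at frequency $N$ is $O(\min(N^3,|t|^{-3/2}))$, and
$$\sup_t\int\min(N^3,|t-t'|^{-\frac32})W(t')\,dt'\lesssim N[W]_N.$$
By the $TT^*$ argument and Schur's test, the localized group maps $L^2$ into $L^2(Wdt,L^\infty)$ with norm $O((N[W]_N)^{1/2})$. The Strichartz estimates \cite{KT} and the Christ--Kiselev lemma \cite{CK} extend this bound to the Duhamel term. The part at frequency $N$ of the data and of the source has size $O(\delta\min(1,D_*/N))$. So Lemma \ref{weights}(c) controls the first term of $q_0$. The other terms are controlled by $W\lesssim1/\la$ and \eqref{hyp}. This proves \eqref{q0}.

We have $h:=\tu-w=\cG\mathsf F$, where $\mathsf F=F$ if $d=3$, and
$$\mathsf F=F+F^0+2w^D_x(t,0^+)\,\delta_0,\qquad F^0=(i\pa_t+\pa_x^2)w^0,$$
if $d=1$. Here $\delta_0$ is the Dirac mass. The trace of $w^D_x$ exists in $L^2_t$, because the frequency decomposition of $w^D/|x|$ converges in $L^2_tL^\infty_x$. In both cases $|w|_t+|\mathsf F-F|'_t\lesssim q_0$.

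\smallskip\emph{Step 2: localization in time.} Split $J$ into intervals $I_n=[\tau_n,\tau_{n+1}]$, where $\tau_0=t_0$ and $\tau_{n+1}=\min(t_1,\tau_n+S\la(\tau_n)^2)$. Let $I_n'=I_{n-1}\cup I_n$ and $I_0'=I_0$. Let $\varphi$ be smooth, equal to $0$ before $\tau_{n-1}$ and to $1$ after $\tau_n$, with $|\varphi'|\lesssim(S\la(\tau_n)^2)^{-1}$. For $n=0$ take $\varphi=1$. Define
$$\cT r(t)=\int_{t_0}^t\min\Big(1,\frac{t-t'}{S\la(t)^2}\Big)\frac{\la(t')r(t')}{(t-t')^{3/2}}\,dt'.$$
We claim that on $I_n'$,
\be\label{comm}
\varphi h=\cG(\varphi\mathsf F+j\delta_0)+h^\flat,\qquad|j(t)|+|h^\flat|_t\lesssim\cT(q+q_0),
\ee
where $j$ and $h^\flat$ vanish before $I_n'$, and $j=0$ if $d=3$.

If $d=3$, take $h^\flat=[\varphi,\cG]F$, and use the dispersive estimate and $\|F\|_1\lesssim\la|F|'_t$.

If $d=1$, the free kernel decays too slowly, and the role of $j$ is to compensate for this. Let $k=(-i\pa_t)^{1/2}$, defined on causal functions by the Laplace transform, with $\mathrm{Re}\,k>0$. The symbol of $\cG$ is $e^{-k|x-x'|}/2k$. Let $\cG_D$ be the Dirichlet operator, with symbol $(e^{-k|x-x'|}-e^{-k(|x|+|x'|)})/2k$. With $h_0=h(\cdot,0)$, the relation $h=\cG\mathsf F$ is equivalent to
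\be\label{DN}
h=\cG_D\mathsf F+e^{-k|x|}h_0,\qquad2kh_0=\int e^{-k|x'|}\mathsf F(dx').
\ee
Set
$$j=2[k,\varphi]h_0-\int[e^{-k|x'|},\varphi]\,\mathsf F(dx').$$
By the second identity in \eqref{DN}, the trace of $\cG(\varphi\mathsf F+j\delta_0)$ at $x=0$ is $\varphi h_0$. By the first one,
$$h^\flat=[\varphi,\cG_D]\mathsf F+[\varphi,e^{-k|x|}]h_0.$$
For $t>0$, the convolution kernels of $k$, $e^{-k|x|}$ and $\cG_D$ are bounded by $Ct^{-3/2}$ times $1$, $|x|$ and $|x||x'|$ respectively. Multiplied by $t$, these distributions are locally integrable functions, as one sees by differentiating their symbols. So the commutators are integral operators with the additional factor $\varphi(t)-\varphi(t')$. Since $|h_0|+\int|x'||\mathsf F|(dx')\lesssim\la(q+q_0)$, we obtain \eqref{comm}.

\smallskip\emph{Step 3: frozen coefficients.} On $I_n'$, rescale with the fixed scale $\la(\tau_n)$, the fixed center $\bar x(\tau_n)$, the time $s'=(t-\tau_n)/\la(\tau_n)^2$ and the phase $\gamma(\tau_n)+s'$. Since $|s'|\le2S$ and $\vartheta=o(1)$, these parameters differ from the true ones by $o(1)$ in rescaled units. Let $\eps_*$ and $F_*$ be $\tu$ and $F$ in these variables. By \eqref{rad} and \eqref{dec},
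$$\|F_*-V\eps_*\|_{X'}+\|\Pi\eps_*\|_X\le o(1)\nu+C\la^{10}.$$
Let $h_*$ be the rescaling of $\cG(\varphi\mathsf F+j\delta_0)=\varphi\tu-\varphi w-h^\flat$. It vanishes at the left endpoint of $I_n'$, and
$$\|i\pa_{s'}h_*-Lh_*\|_{X'}+\|\Pi h_*\|_X\lesssim\la^{\frac32}\big(q_0+\cT(q+q_0)+o(1)q\big).$$
Lemma \ref{lin} gives, with a constant independent of $S$,
$$\|q\|_{L^2(I_n)}\lesssim\|q_0+\cT(q+q_0)+o(1)q\|_{L^2(I_n')}.$$
Square, multiply by $W(\tau_n)$ and sum over $n$. By Lemma \ref{weights}(a), the same inequality holds with both norms replaced by that of $L^2(J,Wdt)$.

\smallskip\emph{Step 4: $\cT$ is small.} By \eqref{basic}, $\la(t')\lesssim\la(t)+\min(|t-t'|^\sigma,\bl)$. Since $\sigma>\frac12$, this gives $\cT1\lesssim S^{-1/2}+\bl^{\alpha/4}$. Next, $\la(t)\approx\la(t')$ when $|t-t'|\le\la(t')^2$. So the kernel $\cT(t,t')$ is bounded by
$$C\la(t')\,|t-t'|^{-\frac32}\min\big(1,|t-t'|/\la(t')^2\big).$$
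For fixed $t'$ this is a decreasing function of $|t-t'|$ with bounded integral. By Lemma \ref{weights}(b), $\int W(t)\cT(t,t')\,dt\lesssim W(t')$. Using $(\cT r)^2\le\cT1\cdot\cT(r^2)$, we find
$$\int_JW(\cT r)^2\lesssim(S^{-\frac12}+\bl^{\frac\alpha4})\int_JWr^2.$$
The function $q$ is bounded on $J$. For $S$ large and $\la^*$ small, we can therefore absorb it in Step 3. With \eqref{q0} we obtain
\be\label{qq}
\int_JW(q+q_0)^2dt\lesssim\delta^2D_*^2.
\ee

\smallskip\emph{Step 5: the Strichartz norm.} The contribution of $w$ to $Y$ is $O(\delta)$. We show that the contribution of $h$ is $o(1)$. If $d=3$, this follows from the endpoint Strichartz estimate, since by \eqref{qq} for $W_1$,
$$\|F\|_{L^2L^{6/5}}^2\lesssim\int_J\la(q+q_0)^2dt\lesssim\bl D_*=o(1).$$

If $d=1$, set $\Xi=\|F+F^0\|_{L^1_xL^2_t}+\|q+q_0\|_{L^2_t}$. We have $|F|+|F^0|\lesssim\la^{-1}\langle x/\la\rangle^{-2}(q+q_0)$. Split $J$ according to the dyadic size of $\la$, and use \eqref{qq} together with $W_1\ge D_*^{1/2}\la^{\alpha/4-1/2}$. Summing a geometric series gives $\Xi^2\lesssim D_*^{3/2}\bl^{1/2-\alpha/4}$. Thus, by \eqref{hyp},
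$$\bl\,\Xi^2\lesssim(C_0/\delta)^{\frac32}\bl^{\frac\alpha8}=o(1).$$
The symbol of $\pa_x\cG$ is bounded, so $\sup_x\|h_x\|_{L^2_t}\lesssim\Xi$ by Plancherel's theorem. Also $\|h_0\|_{L^2_t}\lesssim\bl\,\Xi$. Hence $h$ has norm $O(\bl\,\Xi)$ in $L^2_tL^\infty(|x|\le2\bl)$. Since $\|h\|_\infty^2\lesssim\|h\|_2\|h_x\|_2\lesssim D_*$, its norm in $L^4_tL^\infty(|x|\le2\bl)$ is $O((\bl^2\Xi^2D_*)^{1/4})=o(1)$.

Finally, $(1-\chi(x/\bl))h$ solves the Dirichlet problem on $x>0$ with zero data and a source $F^e$. By the same bounds, $\|xF^e\|_{L^2_{t,x}}^2\lesssim\bl\,\Xi^2=o(1)$. For odd $\phi$ we have $\|x^{-1}e^{it\pa_x^2}\phi\|_{L^2_{t,x}}\lesssim\|\phi\|_2$, which is the estimate of \cite{KY} for radial functions on $\R^3$. Its dual, the Strichartz estimate and the Christ--Kiselev lemma give $\|(1-\chi(x/\bl))h\|_{L^4L^\infty}=o(1)$.
\end{proof}

\section{End of the proof of Proposition \ref{main}}\label{s6}

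Now $S$ is fixed, and constants may depend on it. Since $\la^{-2}\vartheta\nu^2ds\lesssim W_1q^2dt$, Lemmas \ref{almost} and \ref{decay} give
$$|\tilde E(t_1)-\tilde E(t_0)|\lesssim\delta^2D_*^2,\qquad|\tilde M(t_1)-\tilde M(t_0)|\lesssim\bl^2D_*^2.$$
As $|(\cK\eps,\eps)|\lesssim\nu^2\lesssim\la^2D_*^2$, the estimate on $M$ follows. By \eqref{en}, \eqref{interp} and \eqref{hyp},
\be\label{last}
D(t_1)^2\lesssim\delta^2D_*^2+\nu(t_1)^2/\la_1^2.
\ee
Let $[s_0,s_1]$ be the interval $J$ in rescaled time, and let $I=[\max(s_0,s_1-1),s_1]$. On $I$ we have $\la\approx\la_1$ and $W_2\approx1/\la_1$. So Lemma \ref{decay} gives $\int_I\nu^2ds\lesssim\delta^2\la_1^2D_*^2$. There is a time in $I$ at which $\nu\lesssim\delta\la_1D_*$: this follows by averaging if $|I|=1$, and we take $s_0$ otherwise. Integrating \eqref{locmass} from this time, we get $\|\omega^{3/2}\eps(s_1)\|_2^2\lesssim\delta\la_1^2D_*^2$. By \eqref{interp}, $\nu(t_1)^2\lesssim\delta^{1/2}\la_1^2D_*^2$. Then \eqref{last} gives $D(t_1)\lesssim\delta^{1/4}D_*$, so $D(t_1)\le D_*/2$ for small $\delta$.\qed

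\appendix

\section{Proof of the log-log law}\label{appA}

We use the notation of Section \ref{s2} and assume \eqref{expsmall}. For large $s$ we have $\la^\alpha\le\Gamma^2$, so by Lemma \ref{vir},
\be\label{vir2}
b_s\ge c\cR^2-C\Gamma^{1-\kappa}.
\ee
We follow the mass flux argument of \cite{MR06}, but bound the flux from below by testing the equation against a regular solution of a linear ODE. Let $A=\Gamma^{-4\kappa}$ and $\mathcal F=\int_{A\le|y|\le2A}|v|^2$. In exponents, $o(1)$ tends to zero with $b$.

\smallskip\emph{Step 1: the test function.} Let $U=1-b^2r^2/4$, and let $Z$ be the radial solution of $\Delta Z=UZ$ with $Z(0)=1$. Then $Z\ge1$ for $r\le2/b$. With $n=(U^2+b^2)^{1/2}$, the logarithmic derivative of $nZ^2+Z'^2$ is at most
$$|n'|/n+(n+U)/\sqrt n=|n'|/n+2\sqrt{U_+}+O(\sqrt b).$$
Hence $|Z|+|Z'|\le\Gamma^{-o(1)}e^{\Theta_b}$ for $r\le3/b$. For $r\ge3/b$, the function $Y=r^{(d-1)/2}Z$ solves $Y''+k^2Y=0$ with $k^2$ positive, increasing and comparable to $b^2r^2$. So $Y^2+Y'^2/k^2$ is nonincreasing, and $r^{(d-1)/2}(|Z|+|Z'|/r)\le\Gamma^{-1/2-o(1)}$. The same two energy estimates, with the source $-br^2Z/2$, give $|\pa_bZ|\le\langle r\rangle^C\Gamma^{-1/2-o(1)}$.

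Let $\zeta=e^{-ib|y|^2/4}\chi(y/A)Z$. Then $(\Delta-1+ib\Lambda)\zeta$ is supported in $A\le|y|\le2A$, and its $L^2$ norm is at most $A^{1/2}\Gamma^{-1/2-o(1)}$. We take $\kappa$ so small that all the factors $A^C\Gamma^{-1/2-o(1)}$ arising below are at most $\Gamma^{-2/3}$.

\smallskip\emph{Step 2: lower bound on $\mathcal F$.} Let $\mathcal I=(iv,\zeta)$, so that $|\mathcal I|\le\Gamma^{-2/3}$. We differentiate $\mathcal I$ using \eqref{eqv}. Since $|f(v)-f(Q_b)|\le\frac12f(P_b)+C|\eps|^{1+4/d}$ and $Z\ge1$ on the support of $P_b$,
$$(f(v),\zeta)\ge\frac12\int f(P_b)-\Gamma^{-\frac23}\cN^2.$$
By \eqref{psi}, the terms containing $m$ are $O(\cR(\Gamma^{-2\kappa}+\Gamma^{-2/3}\cN))$. Those containing $\mu$ or $b_s$ are $O(\Gamma^{-2/3}\cR^2)$. As $\cR\ge\Gamma^{1/2}$, Young's inequality gives $\mathcal I_s\le-c+A\Gamma^{-1-o(1)}\mathcal F+\Gamma^{-3/4}\cR^2$. Therefore
\be\label{I}
(\Gamma^{1+5\kappa}\mathcal I)_s\le-c\,\Gamma^{1+5\kappa}+b^2\mathcal F+\Gamma^{\frac14}\cR^2.
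\ee

\smallskip\emph{Step 3: the flux.} Let $\phi$ be smooth and nondecreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[3,\infty)$, with $\phi'\ge\frac14$ on $[1,2]$. For $\mathcal O=\int\phi(r/A)|v|^2$, the local conservation of mass reads
$$\mathcal O_s=\int\phi'\Big(\frac rA\Big)\Big[\frac2A\mathrm{Im}(\bar v\pa_rv)-\Big(\frac{\la_s}\la+\frac{A_s}A\Big)\frac rA|v|^2-\frac{m_2\cdot y}{Ar}|v|^2\Big].$$
By \eqref{vir2}, for small $b$,
$$-\frac{\la_s}\la-\frac{A_s}A-|m_2|\ge b-C\cR+\frac{4\pi\kappa}{b^2}\big(c\cR^2-C\Gamma^{1-\kappa}\big)\ge\frac b2.$$
Since $v=\eps$ on the support of $\phi'(r/A)$, we get
$$\mathcal O_s\ge cb\mathcal F-Cb^{-1}A^{-2}\cN^2\ge cb\mathcal F-\Gamma^{7\kappa}\cR^2.$$
Combine this with \eqref{I} and \eqref{vir2}. For a large constant $C'$, the bounded function
$$\mathcal J=\|v\|_2^2-\|Q\|_2^2-\mathcal O+\Gamma^{1+5\kappa}\mathcal I-C'\int_0^be^{-7\kappa\pi/b'}db'$$
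satisfies $\mathcal J_s\le-c\,\Gamma^{1+5\kappa}$. Thus $\int^\infty\Gamma^{1+5\kappa}ds<\infty$. As $b_s$ is bounded, $b\to0$, and then $\cN\to0$ by Lemma \ref{vir}.

\smallskip\emph{Step 4: the law for $b$.} Call a time good if $\cN^2\le\Gamma^{1/2}$. At good times $\mathcal J=\|Q_b\|_2^2-\|Q\|_2^2+O(\Gamma^\kappa)\sim d_0b^2$. At the other times $b_s>0$ by \eqref{vir2}, so there are arbitrarily large good times. If $s_-\le s\le s_+$ are the good times nearest to $s$, then $b(s_-)\le b(s)\le b(s_+)$ and $\mathcal J(s_+)\le\mathcal J(s)\le\mathcal J(s_-)$. Hence $\tilde b:=(\mathcal J/d_0)^{1/2}\sim b$ at all times. For large $s$, \eqref{vir2} and the bound on $\mathcal J_s$ give
$$\big(e^{(1-2\kappa)\pi/b}\big)_s\le1\le\big(e^{(1+6\kappa)\pi/\tilde b}\big)_s.$$
So every limit point of $b\log s$ lies in $[(1-2\kappa)\pi,(1+6\kappa)\pi]$.

Now replace $\kappa$ by any smaller number, and $\eta$ accordingly. By the estimate on $\pa_bQ_b$ in Lemma \ref{Qb}, the two families of profiles differ by $o(b)$. So for large $s$ the solution has a decomposition with respect to the new family, whose normalized parameters differ from the old ones by $o(b)$. Since $b$ and $\cN$ tend to zero, Lemma \ref{vir} and the steps above apply to it, with no further condition on $\delta$. The two rescaled times are equivalent. We conclude that $b\sim\pi/\log s$.

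\smallskip\emph{Step 5: conclusion.} By \eqref{vir2}, as $s\to\infty$ and uniformly in $s'\ge s$,
$$\int_s^{s'}\frac{\cR^2}b\lesssim\log\frac{b(s')}{b(s)}+\int_s^{s'}\Gamma^{\frac12}\le o(1)\Big(1+\int_s^{s'}b\Big).$$
By the Cauchy--Schwarz inequality, $\int_s^{s'}\cR$ obeys the last bound too. Hence
$$\log\frac{\la(s')}{\la(s)}=-(1+o(1))\int_s^{s'}b+o(1).$$
This gives $|\log\la|\sim\pi s/\log s$ and $T-t=\int_s^\infty\la^2\sim\la^2\log s/2\pi$. In particular $\log|\log(T-t)|\sim\log s$, and \eqref{loglog} follows.\qed

\section{Proof of Lemmas \ref{K} and \ref{lin}}\label{appB}

\begin{proof}[Proof of Lemma \ref{K}]
For $\mathbf h=(h,\bar h)$ the equation is $i\mathbf h_s=\mathcal H\mathbf h$, where $\mathcal H=\mathcal H_0+\mathsf V$, $\mathcal H_0=\sigma_3(1-\Delta)$, $\sigma_3=\mathrm{diag}(1,-1)$ and $|\mathsf V|\lesssim e^{-|y|}$. The operator $\sigma_3\mathcal H$ is self-adjoint, so the flow preserves the form $\langle\sigma_3\cdot,\cdot\rangle$. In the strip $|\mathrm{Re}\,z|\le\frac12$, the spectrum of $\mathcal H$ is bounded and discrete. Choose a line $z=z_0+i\tau$, $\tau\in\R$, with $|z_0|<\frac12$, which avoids it. On this line the resolvents satisfy $\|\mathsf R\|_{L^2\to L^2}\lesssim\langle\tau\rangle^{-1}$ and
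$$\mathsf R-\mathsf R_0=-\mathsf R_0\mathsf V\mathsf R_0+\mathsf R_0\mathsf V\mathsf R\mathsf V\mathsf R_0.$$
The kernel of $\mathsf R_0$ is explicit, and $\mathrm{Re}\sqrt{1\pm z}\ge\frac12$. Hence $e^{\pm\jy/4}\mathsf R_0e^{\mp\jy/4}$ has norm $O(\langle\tau\rangle^{-1})$ on $L^2$ and $O(\langle\tau\rangle^{-1/2})$ from $L^2$ to $H^1$. So $\mathsf D=\frac1\pi\int_\R(\mathsf R-\mathsf R_0)\,d\tau$ converges, and $e^{\jy/4}\mathsf De^{\jy/4}$ and its adjoint map $L^2$ into $H^1$.

As $n\to\infty$, $\frac1\pi\int_{-n}^n\mathsf R_0\,d\tau$ converges strongly to $\mathrm{sgn}(\mathcal H_0-z_0)=\sigma_3$. Therefore $\sigma_3+\mathsf D$ is the strong limit of $\frac1\pi\int_{-n}^n\mathsf R\,d\tau$, and it commutes with the flow. It follows that $\|\mathbf h\|_2^2+\langle\sigma_3\mathsf D\mathbf h,\mathbf h\rangle$ is conserved. Define $\cK$ by $(\cK h,h)=\frac12\mathrm{Re}\langle\sigma_3\mathsf D\mathbf h,\mathbf h\rangle$.
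\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
The use of the spectral property for the linearized flow is related to \cite{MS}, and the change of unknown in the localized virial identity to \cite{KMM}.

\emph{Step 1.} Assume first that $\Pi F=0$, so that $\Pi h=0$, and that $F$ is smooth and decaying. Let $\hat h=h-a_1\Lambda Q-ia_2Q$, with $a_1,a_2$ chosen so that $(\hat h,\Lambda Q)=(\hat h,i\Lambda^2Q)=0$. Then $\hat h$ satisfies all the conditions of the spectral property, $h=(1-\Pi)\hat h$, and
$$i\hat h_s=L\hat h+F+ia_3\Lambda Q+a_4Q,\qquad|a_3|+|a_4|\lesssim\|\omega\hat h\|_2+\|F\|_2,$$
with $a_3,a_4$ real. For large $A$, let $\psi=(1+|y|/A)^{-1}$, $\nabla\phi=\psi y$ and $\Lambda_A=\nabla\phi\cdot\nabla+\frac12\Delta\phi$. We have $\nabla^2\phi\ge\psi^2$. For $d\in\{1,3\}$, a computation gives
$$-\tfrac14\Delta^2\phi+\psi\Delta\psi=\tfrac12A^{-2}\psi^4-A^{-1}1_{d=1}\delta_0.$$
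Therefore
$$(-\Delta\hat h,\Lambda_A\hat h)\ge\int\psi^2|\nabla\hat h|^2-\frac14\int\Delta^2\phi\,|\hat h|^2\ge\|\nabla(\psi\hat h)\|_2^2-CA^{-1}\cN(\psi\hat h)^2.$$
Adding the potential terms gives $(L\hat h,\Lambda_A\hat h)\ge H(\psi\hat h)-CA^{-1}\cN(\psi\hat h)^2$. The function $\psi\hat h$ satisfies the orthogonality conditions up to errors $O(A^{-1}\cN(\psi\hat h))$. The products $(i\Lambda Q,\Lambda_A\hat h)$ and $(Q,\Lambda_A\hat h)$ obey the same bound. Also $\|\omega\hat h\|_{H^1}\lesssim\cN(\psi\hat h)$ uniformly in $A$. For a fixed large $A$, the spectral property thus gives
$$\frac d{ds}(i\hat h,\Lambda_A\hat h)\ge c\|\omega h\|_{H^1}^2-C\|F/\omega\|_2^2.$$
By \eqref{coer}, $|(i\hat h,\Lambda_A\hat h)|\lesssim(Lh,h)$, and $|\frac d{ds}(Lh,h)|\lesssim\|\omega h\|_{H^1}\|F/\omega\|_{H^1}$. Hence $\|\omega h\|_{L^2H^1}\lesssim\|F/\omega\|_{L^2H^1}$.

\emph{Step 2.} For general $F$, Step 1 shows that $F/\omega\mapsto\omega(1-\Pi)h$ is bounded on $L^2H^1$. By time reversal, the same holds for the advanced solution operator, which up to sign is the adjoint for the form $(\cdot,i\cdot)$. So the operator is also bounded on $L^2H^{-1}$. By interpolation,
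\be\label{L2}
\|\omega h\|_{L^2L^2}\lesssim\|F/\omega\|_{L^2L^2}+\|\Pi h\|_{L^2X}.
\ee

\emph{Step 3.} Let $V_0=0$ if $d=3$ and $V_0=e^{-y^2}$ if $d=1$. Let $L_0=1-\Delta+V_0$. Then
$$\|e^{-isL_0}\|_{X'\to X}\lesssim\min(|s|^{-\frac12},|s|^{-\frac32})\in L^1(\R).$$
For $d=3$ this follows from the free $L^{3/2}\to L^3$ and $L^1\to L^\infty$ estimates. For $d=1$, the operator $-\pa_y^2+V_0$ has no eigenvalue and no zero resonance. Its group is therefore $O(|s|^{-1/2})$ from $L^1$ to $L^\infty$ \cite{GS}, and $O(|s|^{-3/2})$ from $\jy^{-1}L^1$ to $\jy L^\infty$ \cite{Go}.

Let $h'$ solve $ih'_s=L_0h'+F$ with zero data, so that $\|h'\|_{L^2X}\lesssim\|F\|_{L^2X'}$. The difference $h''=h-h'$ solves both
$$ih''_s=Lh''-(V+V_0)h'\qquad\text{and}\qquad ih''_s=L_0h''-(V+V_0)(h'+h'').$$
By \eqref{L2}, the first equation gives $\|\omega h''\|_{L^2L^2}\lesssim\|h'\|_{L^2X}+\|\Pi h\|_{L^2X}$. The second then gives the same bound for $\|h''\|_{L^2X}$.
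\end{proof}

\begin{thebibliography}{99}
\bibitem{BW} J. Bourgain, W. Wang, Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity, Ann. Sc. Norm. Super. Pisa 25 (1997).
\bibitem{BP} V. Buslaev, G. Perelman, Scattering for the nonlinear Schr\"odinger equation: states close to a soliton, St. Petersburg Math. J. 4 (1993).
\bibitem{Ca} T. Cazenave, Semilinear Schr\"odinger equations, Courant Lecture Notes 10, 2003.
\bibitem{CK} M. Christ, A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).
\bibitem{FMR} G. Fibich, F. Merle, P. Rapha\"el, Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation, Phys. D 220 (2006).
\bibitem{Go} M. Goldberg, Transport in the one-dimensional Schr\"odinger equation, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{GS} M. Goldberg, W. Schlag, Dispersive estimates for Schr\"odinger operators in dimensions one and three, Comm. Math. Phys. 251 (2004).
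\bibitem{KY} T. Kato, K. Yajima, Some examples of smooth operators and the associated smoothing effect, Rev. Math. Phys. 1 (1989).
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{Ki} K. Kim, Rigidity of smooth finite-time blow-up for equivariant self-dual Chern--Simons--Schr\"odinger equation, arXiv:2210.05412.
\bibitem{KKO} K. Kim, S. Kwon, S.-J. Oh, Blow-up dynamics for radial self-dual Chern--Simons--Schr\"odinger equation with prescribed asymptotic profile, arXiv:2409.13274.
\bibitem{KMM} M. Kowalczyk, Y. Martel, C. Mu\~noz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, J. Amer. Math. Soc. 30 (2017).
\bibitem{KK} B. Kwak, S. Kwon, A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation, arXiv:2602.21968.
\bibitem{LMR} S. Le Coz, Y. Martel, P. Rapha\"el, Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation, Rev. Mat. Iberoam. 32 (2016); arXiv:1406.6002.
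\bibitem{MMR1} Y. Martel, F. Merle, P. Rapha\"el, Blow up for the critical generalized Korteweg--de Vries equation I: dynamics near the soliton, Acta Math. 212 (2014).
\bibitem{MMR3} Y. Martel, F. Merle, P. Rapha\"el, Blow up for the critical gKdV equation III: exotic regimes, Ann. Sc. Norm. Super. Pisa 14 (2015).
\bibitem{MP} Y. Martel, D. Pilod, Continuum of finite point blowup rates for the critical generalized Korteweg--de Vries equation, arXiv:2601.20801.
\bibitem{MS} J. Marzuola, G. Simpson, Spectral analysis for matrix Hamiltonian operators, Nonlinearity 24 (2011).
\bibitem{Ma} N. Matsui, Remarks on minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation, arXiv:2012.14562.
\bibitem{Me90} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. 129 (1990).
\bibitem{Me93} F. Merle, Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power, Duke Math. J. 69 (1993).
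\bibitem{MR03} F. Merle, P. Rapha\"el, Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation, Geom. Funct. Anal. 13 (2003).
\bibitem{MR04} F. Merle, P. Rapha\"el, On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation, Invent. Math. 156 (2004).
\bibitem{MR05} F. Merle, P. Rapha\"el, The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation, Ann. of Math. 161 (2005).
\bibitem{MR05b} F. Merle, P. Rapha\"el, Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation, Comm. Math. Phys. 253 (2005).
\bibitem{MR06} F. Merle, P. Rapha\"el, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation, J. Amer. Math. Soc. 19 (2006).
\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, The instability of Bourgain--Wang solutions for the $L^2$ critical NLS, Amer. J. Math. 135 (2013).
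\bibitem{Pe} G. Perelman, On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation, Ann. Henri Poincar\'e 2 (2001).
\bibitem{Ra} P. Rapha\"el, Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation, Math. Ann. 331 (2005).
\bibitem{RS} P. Rapha\"el, J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. 24 (2011).
\bibitem{We} M. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985).
\bibitem{YRZ} K. Yang, S. Roudenko, Y. Zhao, Blow-up dynamics and spectral property in the $L^2$-critical nonlinear Schr\"odinger equation in high dimensions, Nonlinearity 31 (2018).
\end{thebibliography}

\end{document}
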